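# Binary search trees under prolonged updates: a proof of the Culberson–Munro conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** A binary search tree with $n$ keys is updated repeatedly by inserting a fresh random key and deleting a random key with the textbook algorithm. Culberson and Munro conjectured that the average depth in the steady state is asymptotic to $\sqrt{2n/(9\pi)}$. We prove this for Hibbard's algorithm and for Knuth's variant. We also determine the depths of all keys simultaneously, and hence the height. For Hibbard's algorithm we describe the approach to the steady state and prove cutoff at $n^2$ updates. The proof extends the representation of depth by records to trees with deletions.

## 1. The problem and the results

Keys are inserted at the leaves as usual. There are two standard rules for deleting the key $x$ held by a node $v$. To *splice out* a node with at most one child is to replace it by that child, if any.

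* **Rule H** (Hibbard [8]). If $v$ has no right child, splice out $v$. Otherwise copy the successor of $x$ into $v$ and splice out the node that held the successor.
* **Rule K** (Knuth [10]). The same, except that $v$ is also spliced out if it has no left child.

An *update* of a tree with $n$ keys inserts an independent key, uniform on $(0,n)$, and then deletes one of the $n+1$ keys, chosen uniformly. Any other continuous key distribution gives the same tree shapes.

This Markov chain converges to a unique stationary law. Indeed, suppose that during $2n$ updates the inserted keys decrease and keys are deleted in order of arrival. This event has a fixed positive probability, and it produces a left path on the last $n$ keys whatever the initial state. So Doeblin's condition holds.

### Previous results

Without deletions the average depth is asymptotic to $2\log n$. With deletions, Jonassen and Knuth [9] solved the case of trees with at most three nodes, which already requires Bessel functions. Eppinger [6] found experimentally that large trees deteriorate.

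Culberson [1] and Culberson and Munro [2] explained the deterioration by a model in which the keys on the leftmost path perform coalescing random walks. Their model and simulations led to the conjecture that the stationary average depth is asymptotic to $\sqrt{2n/(9\pi)}$; see Knuth [10, §6.2.2].

In [3] they proved the order $\Theta(\sqrt n)$ for a different process, the *exact fit domain* model. There the deleted key is reinserted at once, so the key set never changes. For fresh random keys, to my knowledge, not even the order of magnitude had been proved. Panny [12] surveys the history.

### New results

Let $d_l$ be the depth of the $l$th smallest key. The notation $\tilde O$ hides a fixed power of $\log n$.

**Theorem 1.** In the steady state, under either rule,
$$
\mathbb E\max_{1\le l\le n}\Big|d_l-\sqrt{2/\pi}\,\big(\sqrt n-\sqrt l\big)\Big|=\tilde O(n^{1/3}).
$$
Consequently, with errors measured in $L^1$,
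$$
\frac1n\sum_{l=1}^n d_l=\sqrt{\frac{2n}{9\pi}}+\tilde O(n^{1/3}),
\qquad
\text{height}=\sqrt{\frac{2n}{\pi}}+\tilde O(n^{1/3}).
$$

If updates delete first and insert second, the stationary tree on $n+1$ keys is our tree with one more leaf. So Theorem 1 also covers that convention.

**Theorem 2.** Use rule H.

(a) Start from any search tree on $n$ independent uniform keys, and let $L$ be its height. After $m$ updates, uniformly in $m$,
$$
\mathbb E\max_l\Big|d_l-\sqrt{2/\pi}\,\big(\sqrt{\min(m/n,\,n)}-\sqrt l\big)^+\Big|\le \mathbb EL+\tilde O(n^{1/3}).
$$

(b) Fix $\delta\in(0,1)$. The worst-case total variation distance from stationarity tends to $1$ after $\lfloor(1-\delta)n^2\rfloor$ updates, and to $0$ after $\lceil(1+\delta)n^2\rceil$ updates.

Symmetrized deletion rules, for which logarithmic depth is conjectured, are not treated here.

### Method

Grübel and Stefanoski [7], building on Devroye [5], avoid tree recursions. They read depth from the records in the plot of keys against insertion times, and condition on the time structure. We do the same, with each insertion time replaced by a lifetime interval.

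The running maximum that defines the records then becomes a flow of coalescing walks, in which the *key* plays the role of time. This flow resembles the disturbance flows of Norris and Turner [11], although we use no results about them. The focus on the leftmost path is due to Culberson and Munro.

### Conventions and tools

Throughout, $n$ is large, $C$ denotes absolute constants, and
$$
\Lambda=\lceil\log^2n\rceil,\qquad w=\lceil 2\Lambda^3\sqrt n\,\rceil,\qquad S=\lfloor n^{2/3}/\Lambda^2\rfloor .
$$
"W.o.p." means with probability $1-O(n^{-c})$ for every fixed $c$. Besides the Chernoff and bounded differences inequalities [4], we use two published results.

* **Freedman's inequality** in continuous time [13]. A martingale started at $0$, with jumps bounded by $b$ and predictable quadratic variation at most $V$, reaches absolute value $a$ with probability at most $2\exp(-a^2/(2V+2ab))$.
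* **Witsenhausen's theorem** [14]. The maximal correlation of $X$ and $X'$ is the supremum of $\operatorname{Corr}(\psi(X),\psi'(X'))$ over square-integrable functions. For finitely many independent pairs $(X_i,X_i')$, the maximal correlation of the vectors $(X_i)$ and $(X_i')$ is the largest of the maximal correlations of the pairs.

## 2. Records, tracks and walks

### Lifetimes

Number the updates backwards from the present as $k=1,2,\dots$, and store the keys in $n+1$ slots. Let the $A_k$ be uniform slots and the $U_k$ uniform keys, all independent. Update $k$ puts $U_k$ into the empty slot $A_{k+1}$ and then empties slot $A_k$.

*Time $y\ge0$* refers to the state $\lfloor ny\rfloor$ updates before the present. Thus larger times lie further in the past. Keys alive at time $0$ are called *current*.

A key is alive during a *lifetime* $I=[a_I,b_I)$ with endpoints on the grid $n^{-1}\mathbb Z_{\ge0}$. We write $x_I$ for this key and ignore empty lifetimes. Every $y\ge0$ lies in exactly $n$ lifetimes. At each positive grid point, at most one lifetime begins and at most one ends.

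We call the family of lifetimes the *schedule*. It depends only on $(A_k)$. Given the schedule, the keys $x_I$ are therefore independent and uniform.

Fix a grid time $h\le2n$. Place any search tree on the keys alive at time $h$, call its nodes *initial*, and run the updates up to the present. **Under rule K we always take $h=2n$.**

### Ages and records

The node created by update $k$ has *age* $k/n$. Give the initial nodes distinct ages greater than $h$, decreasing away from the root. An age stays with its node when a key is copied into that node.

Splicing preserves ancestry among the surviving nodes, so ages always decrease away from the root. This gives the record description of the tree: a node $v$ lies on the root path of a node $v'$ exactly when $v$ is the oldest node with key between those of $v$ and $v'$, inclusive.

In particular, keys and ages determine the tree. The *spine*, meaning the path from the root to the minimum, consists of the nodes that are older than every node with a smaller key.

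### Tracks

A *track* stays at a key until that key is deleted, and then moves to its successor. If there is no successor, the track *falls off*. A track that does not fall off *ends* at a current key. From time $h$ to the present, the following hold.

* **(T1)** While a node exists, its key follows a track.
* **(T2)** A track on the spine stays on the spine until it falls off.
* **(T3)** Under H, a deletion gives the successor the larger of its own age and that of the deleted key. So the age along a track never decreases. Under K, the age along a spine track can decrease only when its key is deleted while being the minimum.

(T1) is immediate. For (T3), let $v$ hold the deleted key. If $v$ has no right child, the successor is at an ancestor of $v$. Otherwise rule H moves the successor up from a descendant into $v$. For a spine node the two rules differ only at the minimum.

For (T2), the successor of a deleted spine key is at the parent, or is copied into the same node, or is the new minimum. Other updates leave a spine key on the spine.

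### Walks

For a lifetime $I$, define the nondecreasing map
$$
f_I(y)=\begin{cases}b_I,&y\in I,\\ y,&y\notin I.\end{cases}
$$
For $0\le z\le x\le n$, define $\Gamma(x,z)$ by starting at $0$ and applying the maps $f_I$ with $x_I\in(z,x]$, in decreasing order of $x_I$. Define $\Gamma(x-,z)$ in the same way using $(z,x)$.

Almost surely only finitely many moves occur. Indeed, there are at most $n^k$ possible sequences of $k$ moves, and each has decreasing keys with probability $1/k!$.

Without deletions we would have $f_I(y)=\max(y,b_I)$, and the moves would be exactly the records of [7].

**Lemma 3.** Let $x>z$ be a current key. The track started at time $y$ from the smallest key above $z$ ends at $x$ if and only if
$$\Gamma(x-,z)\le y<\Gamma(x,z).$$

*Proof.* Fix $R$ and discard the lifetimes that miss $[0,R]$. This affects neither condition for $y\le R$. So it suffices to treat a finite family, in which a track leaving $x_J$ moves to the smallest larger key alive at time $a_J-1/n$.

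Lower the level $z$ from $x$, and consider the set of times $y$ whose track ends at $x$. At first this set is the lifetime of $x$, as claimed.

Suppose the set is $[p,q)$ just before the level passes a key $x_J$. Nothing changes for $y\notin J$. For $y\in J$ the track now starts at $x_J$. It ends at $x$ exactly when $a_J-1/n\in[p,q)$, that is, when $p<a_J\le q$. The new set is therefore $[p,q)\cup J$ if $p<a_J\le q$, and $[p,q)\setminus J$ otherwise. In both cases it equals $[f_J(p),f_J(q))$. ∎

Only current keys move the point $0$. So $x\mapsto\Gamma(x,z)$ is a nondecreasing step function that jumps only at current keys, and the intervals in Lemma 3 tile $[0,\Gamma(n,z))$. Let
$$
B_z=\{\text{current keys }x>z:\ \Gamma(x-,z)<\Gamma(x,z)\}.
$$
We will use two facts.

* **(B1)** If $z\le z'$, then $B_z\cap(z',n)\subset B_{z'}$. This holds because walks that meet stay together.
* **(B2)** If a track ends at $x>z$ and once held a key $\le z$, then $x\in B_z$. Indeed, just after crossing $z$ it was at the smallest key above $z$.

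We will see that the spine is essentially $B_0$. Sections 3 and 4 count this set.

## 3. One walk and two walks

Call the schedule *regular* if, for all $y\in[0,4n]$ and $r\ge0$,
$$
b_I\le y+\Lambda\ \text{ for all } I\ni y,
\qquad
\Big|\frac1n\#\{I\ni y:b_I>y+r\}-e^{-r}\Big|\le\frac{2\Lambda}{\sqrt n}. \tag{1}
$$
For a grid point $y$ and $r=j/n$, the count in (1) is the number of slots missed by $j+1$ independent choices. Its mean is $n(1+1/n)^{-j}$. Apply Markov's inequality at $j=n\Lambda$, and bounded differences for $j\le n\Lambda$. A union bound shows that the schedule is regular w.o.p.

**In Sections 3 and 4 we condition on a regular schedule.** All estimates are uniform over such schedules.

By (1), the mean jump of a walk is $1+\tilde O(n^{-1/2})$. Over $n$ steps, this error could be as large as the fluctuations we need to study. We first remove it by a change of coordinate.

**Lemma 4.** There are $\varphi:[0,\infty)\to\mathbb R$ and $\gamma=O(\Lambda^2/\sqrt n)$ such that
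$$
|\varphi(y')-\varphi(y)-(y'-y)|\le\gamma(1+|y'-y|)
$$
for all $y,y'$, and such that for $y\le4n$,
$$
\frac1n\sum_{I\ni y}\big(\varphi(b_I)-\varphi(y)\big)=1+O(\Lambda^4/n).
$$

*Proof.* Put
$$
P\psi(y)=\frac1n\sum_{I\ni y}\psi(b_I),\qquad Q\psi(y)=\int_0^\infty e^{-r}\psi(y+r)\,dr.
$$
Let $g(y)=n^{-1}\sum_{I\ni y}(b_I-y)-1$ for $y\le4n$, and let $g=0$ elsewhere. By (1), $\|g\|_\infty=O(\Lambda^2/\sqrt n)$.

The function $g_1=Pg$ is bounded by $\|g\|_\infty$. It is a right-continuous step function with jumps of size at most $2\|g\|_\infty/n$ at grid points. Hence
$$\chi(y)=\int_0^yg_1(r)\,dr-g_1(y)$$
has variation $O(\|g\|_\infty)$ on every unit interval.

Integration by parts gives $Q\chi-\chi=g_1$. For $y\le4n$, (1) gives
$$
(P-Q)\chi(y)=\int_{(0,\infty)}\Big(\frac1n\#\{I\ni y:b_I\ge y+r\}-e^{-r}\Big)\,d\chi(y+r)=O(\Lambda^4/n).
$$
Take $\varphi(y)=y+g(y)-\chi(y)$. The first claim follows from the bounds on $g$ and $g_1$. For the second,
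$$
P\varphi-\varphi=(1+g)+(g_1-g)-g_1+O(\Lambda^4/n)\quad\text{on }[0,4n]. \qquad∎
$$

We will reveal the keys in two different ways, so we state the next lemma for a general filtration. A *walk* $(Y_s)$ jumps to $b_I$ when a lifetime $I$ containing it *fires*. Lifetimes fire one at a time, with intensities $\lambda_I(s)$. The walk is *$\eta$-accurate until* a stopping time $\sigma$ if, for $s<\sigma$,
$$
Y_s\le4n,\qquad \sum_{I\ni Y_s}|\lambda_I(s)-1/n|\le\eta .
$$

**Lemma 5.** Let $Y\le Y'$ be walks driven by the same firings, both $\eta$-accurate until $\sigma$. Let $D=Y_0'-Y_0$, and let $\tau$ be their meeting time. For $1\le t\le n$, put
$$
\rho=\min(\tau,\sigma,t),\qquad \theta=\eta\Lambda^2\sqrt t+\Lambda^4/\sqrt t .
$$
If $\theta$ is below a sufficiently small absolute constant, then:

(a) $\mathbb E\rho\le C(1+D)\sqrt t$.

(b) If $D\le\Lambda$, then $\mathbb E\rho=D\sqrt{2t/\pi}+O\big(\theta\Lambda\sqrt t+t\,\mathbb P(\sigma<t)\big)$.

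*Proof.* Let $Z_s=\varphi(Y_s')-\varphi(Y_s)$. Then $Z_s\ge-\gamma$, and $Z_s=0$ once the walks meet.

Let $\kappa_s$ be the total intensity of the lifetimes containing both walks. Any such firing merges the walks, so $\mathbb E\int_0^\rho\kappa_s\,ds\le1$.

Before $\sigma$, Lemma 4 and (1) show that $\varphi(Y)$ and $\varphi(Y')$ each have drift $1+O(\Lambda^4/n+\eta\Lambda)$. The squared jumps of each accumulate at rate $2+O(\Lambda^4/\sqrt n+\eta\Lambda^2)$. Therefore, before $\rho$:

* $Z$ has jumps of size $O(\Lambda)$, at total rate $O(1)$;
* its drift is $O(\theta/\sqrt t)$;
* its squared jumps accumulate at rate $4+O(\theta+\Lambda^2\kappa_s)$.

Let $\xi$ be standard normal, write $a^-=\max(-a,0)$, and define
$$
u(r,\zeta)=r-\tfrac12\,\mathbb E\big[\big((\zeta+2\sqrt r\,\xi)^-\big)^2\big].
$$
Then $u(r,0)=0$ and $u(r,\zeta)\le r$. For $r>0$, differentiation gives
$$
u_r=1+2u_{\zeta\zeta},\quad u_\zeta=\mathbb E(\zeta+2\sqrt r\,\xi)^-,\quad -1\le u_{\zeta\zeta}\le0,\quad |u_{\zeta\zeta\zeta}|\le r^{-1/2}.
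$$
In particular, $0\le u_\zeta\le\sqrt r+1$ for $\zeta\ge-1$, and
$$
0\le\zeta\sqrt{2r/\pi}-u(r,\zeta)\le\zeta^2/2. \tag{2}
$$

By Taylor's formula, the drift of $u(t-s,Z_s)$ before $\rho$ is
$$
-1+O\big(\theta+\Lambda^2\kappa_s+\Lambda^3(t-s)^{-1/2}\big).
$$
Since $\int_0^\rho(t-s)^{-1/2}ds\le2\rho/\sqrt t$, optional stopping gives
$$
(1+O(\theta))\,\mathbb E\rho=u(t,Z_0)-\mathbb E\,u(t-\rho,Z_\rho)+O(\Lambda^2).
$$
Moreover,
$$-C\Lambda^2\le u(t-\rho,Z_\rho)\le t\,\mathbf 1_{\{\sigma<t\}}.$$
The lower bound follows from $Z_\rho\ge-\gamma$. For the upper bound, if $\sigma\ge t$ then either $Z_\rho=0$ or $\rho=t$.

Both claims now follow from (2) and $|Z_0-D|\le\gamma(1+D)$. ∎

**Lemma 6.** Let each lifetime fire once, at an independent uniform time in $(0,n)$, except possibly for one specified lifetime that never fires. Consider one or two walks started in $[0,\Lambda]$. Use the filtration generated by their moves and by the identities of the lifetimes causing them.

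The walks are $O(\Lambda^5/n)$-accurate until a stopping time $\sigma$ that equals $n$ w.o.p. Moreover, w.o.p. each walk satisfies
$$
|Y_{s'}-Y_s-(s'-s)|\le C\Lambda^2\sqrt{1+s'-s}\qquad(0\le s\le s'\le n). \tag{3}
$$

*Proof.* Call a lifetime *exposed* while it contains a walk, and *spent* once it has moved a walk. The exceptional lifetime is spent from the start. Let $e_I(s)$ be the total exposure of $I$ up to $s$.

For an unspent lifetime, the history says only that it did not fire while exposed. Given the history, the firing times of the unspent lifetimes are thus independent, each uniform on the complement of its exposure set. So an exposed lifetime has intensity $1/(n-e_I(s))$ if it is unspent, and $0$ if it is spent.

Let $\sigma$ be the first time, capped at $n$, at which one of the following happens:

* a walk exceeds $3n$;
* some $e_I$ reaches $\Lambda^5$;
* some point lies in more than $\Lambda^5$ spent lifetimes.

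The walks are $3\Lambda^5/n$-accurate until $\sigma$. Until then, each has jumps at most $\Lambda$, jump rate at most $2$, and drift $1+O(\Lambda^2/\sqrt n)$.

Apply Freedman's inequality to the stopped walks and their jump counts, compensated, between all pairs of integer times. Interpolate by monotonicity. W.o.p., for all $s\le s'\le\sigma$, (3) holds and there are $O(s'-s+\Lambda)$ jumps in $[s,s']$.

On this event, up to and including $\sigma$, the walks stay below $2n$. Each spends time $O(\Lambda^4)$ in any interval of length $2\Lambda$, and jumps from that interval $O(\Lambda^4)$ times. The lifetimes involved have length at most $\Lambda$. So all exposures are $O(\Lambda^4)$, and each point lies in $O(\Lambda^4)$ spent lifetimes. None of the three stopping conditions has occurred, and hence $\sigma=n$. ∎

Take the firing time of $I$ to be $(x-x_I)\bmod n$. Up to the convention at its jumps, the walk from $0$ is then $s\mapsto\Gamma(x,x-s)$ for $s\le x$. Apply (3) for integer $x$ and use monotonicity in $x$. W.o.p.,
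$$
|\Gamma(x,z)-(x-z)|\le\Lambda^3\sqrt{1+x-z}<w\qquad(0\le z\le x\le n). \tag{4}
$$

Next let $I\ni0$, and condition on $x_I=z+r$. This key belongs to $B_z$ exactly when the walks from $0$ and $b_I$, driven by the other lifetimes, have not met by time $r$. The law of their meeting time $\tau_I$ does not depend on $r$. Thus, for $z+t\le n$,
$$
\mathbb E|B_z\cap(z,z+t]|=\sum_{I\ni0}\int_0^t\mathbb P(\tau_I>r)\frac{dr}{n}=\frac1n\sum_{I\ni0}\mathbb E\min(\tau_I,t).
$$
By (1), $n^{-1}\sum_{I\ni0}b_I=1+\tilde O(n^{-1/2})$. Lemmas 5(b) and 6 therefore give
$$
\mathbb E|B_z\cap(z,z+t]|=\sqrt{2t/\pi}+\tilde O(1). \tag{5}
$$
Here Lemma 5 applies when $t\ge\Lambda^9$. For smaller $t$, (5) holds because its left side is at most $t$.

## 4. Concentration of $B_z$

**Lemma 7.** W.o.p., for all integers $z\ge0$, $n^{1/4}\le s\le S$ and $\sqrt s\le\ell\le S$,
$$
|B_z\cap(z+s,z+s+\ell]|=O(\Lambda^4\ell/\sqrt s).
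$$

*Proof.* By a union bound, it suffices to fix $z,s,\ell$ with $z+s<n$. Put $x=\min(z+s+\ell,n)$.

This time reveal *all* keys in $(z,x]$, in decreasing order. After a length $r\le2S$ has been swept, each unrevealed lifetime has intensity $1/(n-r)$.

Follow the walks $\Gamma(x',\cdot)$, for $x'\in[z+s,x]$, from level $z+s$ down to level $z$. Measure their running time from level $z+s$. Let $\sigma$ be the first time at which one of the following holds:

* a walk exceeds $3n$;
* two walks are more than $W=5\Lambda^3\ell$ apart;
* a point of $[0,4n]$ lies in more than $4S$ revealed lifetimes.

By (4) and Chernoff's bound, w.o.p. this does not happen by time $s$. Until $\sigma$, the walks are $O(S/n)$-accurate.

Run $\Lambda$ rounds of length $t=\lfloor s/\Lambda\rfloor$. In each round Lemma 5 applies conditionally on the past, with $\theta=O(1/\Lambda)$.

Let $G_i$ be the number of distinct positions after $i$ rounds, minus one. This sequence is nonincreasing, $G_0\le n$, and the count to be bounded is at most $G_\Lambda$.

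Apply Lemma 5(a) and Markov's inequality to each pair of adjacent positions. On $\{\sigma>it\}$ we obtain
$$
\mathbb E\big[G_{i+1}\mathbf 1_{\{\sigma>(i+1)t\}}\mid\mathcal F_{it}\big]\le C(G_i+W)/\sqrt t .
$$
The right side is at most $G_i/2$ whenever $G_i\ge k:=4CW/\sqrt t$. Hence
$$
\mathbb E\big[G_\Lambda\mathbf 1_{\{G_\Lambda\ge k,\ \sigma>\Lambda t\}}\big]\le n2^{-\Lambda}.
$$
So $G_\Lambda<k$ w.o.p. ∎

**Proposition 8.** For $z\in\{0,5w\}$, let
$$
\Delta_z=\sup_{z\le x\le n}\Big|\,|B_z\cap(z,x]|-\sqrt{2(x-z)/\pi}\,\Big|.
$$
Then $\mathbb E\Delta_z=\tilde O(n^{1/3})$.

*Proof.* Put $c_j=\min(z+S+jw,n)$. For the $M\le n/w+1$ indices $j\ge0$ with $c_j<n$, let
$$N_j=|B_z\cap(c_j,c_{j+1}]|.$$
Apply (B1) and Lemma 7 at level $c_j-S$, with $s=S$ and $\ell=w$. This gives $N_j=\tilde O(n^{1/6})$ w.o.p. Together with (5), it follows that
$$
\sum_j\mathbb EN_j^2=\tilde O(n^{2/3}). \tag{6}
$$

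*Localization.* Let $E_j$ be the event that
$$|\Gamma(x,z')-(x-z')|\le w\quad\text{for all }x\in[c_j,c_{j+1}],\ z'\in[z,x].$$
Put $N_j'=N_j\mathbf 1_{E_j}$. By (4), w.o.p. $N_j'=N_j$ for all $j$.

As long as one of these walks obeys this bound, a lifetime $I$ can move it only if $x_I$ lies in
$$
R_{j,I}=\{v\in(0,n):|v+b_I-c_j|\le3w\}.
$$
So erasing every key $x_I\notin R_{j,I}$ can alter a walk only after it has violated the bound. Also, $N_j+1$ is the number of distinct endpoints of these walks. Therefore $N_j'$ is a function of the variables
$$X_{j,I}=x_I\mathbf 1_{\{x_I\in R_{j,I}\}},$$
of which only finitely many are nonconstant.

*Correlations.* Suppose $|j-k|\ge7$. Then $R_{j,I}$ and $R_{k,I}$ are disjoint, and each has probability at most $p=6w/n$.

Let $\psi(X_{j,I})$ and $\psi'(X_{k,I})$ have mean $0$ and variance $1$. Since $(\psi-\psi(0))(\psi'-\psi'(0))=0$, we have $\mathbb E\psi\psi'=-\psi(0)\psi'(0)$. The zero means and Cauchy–Schwarz give
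$$|\psi(0)|,\ |\psi'(0)|\le\sqrt p/(1-p).$$
So the pair $(X_{j,I},X_{k,I})$ has maximal correlation at most $2p$.

These pairs are independent for different $I$. Witsenhausen's theorem now gives
$$|\operatorname{Cov}(N_j',N_k')|\le2p\sqrt{\operatorname{Var}N_j'\,\operatorname{Var}N_k'}.$$
Since $pM=O(1)$, every set $A$ of indices satisfies
$$
\operatorname{Var}\sum_{j\in A}N_j'\le C\sum_{j\in A}\operatorname{Var}N_j' .
$$

*The supremum.* Each initial segment of indices is a disjoint union of $O(\log n)$ dyadic intervals. Each index lies in $O(\log n)$ dyadic intervals. By Cauchy–Schwarz and (6),
$$
\mathbb E\max_k\Big(\sum_{j\le k}(N_j'-\mathbb EN_j')\Big)^2\le C\log^2n\sum_j\operatorname{Var}N_j'=\tilde O(n^{2/3}).
$$
The means are given by (5). The same formula shows that the omitted interval $(z,z+S]$ contributes $O(n^{1/3})$ in expectation. Interpolating between the points $c_j$ by monotonicity costs $O(\sqrt w)$. ∎

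## 5. From walks to depths

We now drop the conditioning on the schedule. Let $\mathcal G$ be the event that (1), (4), the conclusion of Lemma 7 and the following two statements all hold.

* **(G1)** For every integer $0\le k\le n^{1/3}$, every open interval of length $\Lambda$ in $[0,n]$ contains a key that is alive throughout $[k,k+1]$.
* **(G2)** Every interval of length $\ell\ge\Lambda$ contains $O(\ell)$ current keys. For every $l$, the $l$th smallest current key is within $w$ of $l$.

By (1), at least $n/3$ lifetimes contain $[k,k+1]$. So Chernoff's bound gives (G1) and (G2) w.o.p., and $\mathcal G$ holds w.o.p. This event does not depend on the initial tree.

On $\mathcal G$, Lemma 3 and (4) give two further properties of tracks.

* **(T4)** Suppose that at time $y$ a track is at the key $z$, or at the smallest key above $z$. If it ends at $x$, then
$$|y-(x-z)|\le\Lambda^3\sqrt{1+x-z}<w.$$
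* **(T5)** If $y+z\le n-w$, then the track from the smallest key above $z$ at time $y$ exists and does not fall off.

For a track at the key $z$ itself, (T4) follows by letting the level increase to $z$. (T5) holds because $y<\Gamma(n,z)$.

**Lemma 9.** On $\mathcal G$, any root path in the current tree contains $\tilde O(n^{1/3})$ non-initial nodes with keys in any given interval of length $5w$.

*Proof.* Put $T=n^{1/3}$ and $s=\lfloor T/4\rfloor$.

*Nodes older than $T$.* Suppose such a node holds $x\in(js,(j+1)s]$. By (T1) and (T4), its key at time $T$ was less than $x-T/2\le(j-1)s$. By (B2), $x\in B_{(j-1)s}$. Lemma 7 with $\ell=s$ allows $\tilde O(\sqrt s)$ such keys for each $j$. The total is $\tilde O(w/\sqrt s)=\tilde O(n^{1/3})$.

*Nodes of age at most $T$.* Those on the path all lie in the subtree of the highest one, $v$. The keys of a subtree are consecutive. Call the nearest keys outside it, on either side, its *boundaries*, using $0$ or $n$ when there is no such key.

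When $v$ was created, its boundaries were at most $\Lambda$ apart, by (G1). An insertion does not change them. A deletion changes a boundary only if it deletes that boundary, which is then replaced by an adjacent key.

So a boundary never passes a living key. By (G1), it moves at most $\Lambda$ during each time interval $[k,k+1]$. The current boundaries of $v$ are therefore $O(\Lambda T)$ apart. By (G2), its subtree has $O(\Lambda T)$ nodes. ∎

**Lemma 10.** On $\mathcal G$, the current tree has the following properties.

(a) Every key in $B_0\cap(0,h-w]$ is on the spine.

(b) If a non-initial spine node has key $x>5w$, then $x\in B_{5w}$ and $x\le h+2w$.

(c) Every interval of length $3w$ in $[0,n]$ contains the key of a spine node or of an initial node.

*Proof.* (a) Such a key $x$ is the end of a track started at the minimum at some time $y$. By (T4), $y<x+w\le h$. Now apply (T2).

(b) Call the node $v$, and put $y=\min(h,x-2w)$. By (T4) and (T5), the track from the minimum at time $y$ ends at a key $x'<x$. Since $v$ is on the spine, it is older than the node holding $x'$.

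If $y=h$, then $h<n$, so the rule is H. By (T3), $x'$ is held by an initial node. Then $v$ is initial too, a contradiction. Hence $y=x-2w<h$.

Let $y'\le y$ be the most recent grid time at which this track is at the minimum. Two applications of (T4) give
$$y'>x'-w>y-2w=x-4w.$$
From then to the present, the key of the track is never deleted while being the minimum. Otherwise the track would be at the minimum again.

By (T2) and (T3), the node holding $x'$ has age greater than $y'$, and hence so does $v$. Thus $v$ existed at time $y'$. By (T1) and (T4), its key at that time was less than $x-y'+w<5w$. Now apply (B2).

(c) Let $w\le c\le n-w$. If $c\le h$, the track from the minimum at time $c$ ends on the spine within $w$ of $c$.

If $c>h$, the rule is H. The track from the smallest key above $c-h$ at time $h$ ends within $w$ of $c$. By (T3), it ends at an initial node. ∎

### Proof of Theorems 1 and 2(a)

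Work on $\mathcal G$, and consider the root path to a current key $x$. Its nodes fall into three groups.

1. *Initial nodes.* There are at most $L+1$, where $L$ is the initial height, because ancestry among surviving nodes is preserved. If $h=2n$ there are none, by (T1) and (T4).

2. *Non-initial nodes off the spine.* They lie in the subtree of the highest one, and this subtree contains neither spine nodes nor initial nodes. By Lemma 10(c), its keys span at most $3w$. By Lemma 9, this group has $\tilde O(n^{1/3})$ nodes.

3. *Non-initial spine nodes.* The path contains all spine nodes with keys greater than $x$, and exactly one other spine node. By Lemma 9, only $\tilde O(n^{1/3})$ nodes in this group have keys in $(0,5w]$.

Parts (a) and (b) of Lemma 10 now give
$$
|B_0\cap(x,h-w]|\ \le\ \operatorname{depth}(x)\ \le\ |B_{5w}\cap(x,h+2w]|+L\mathbf 1_{\{h<2n\}}+\tilde O(n^{1/3}).
$$
Both cardinalities equal
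$$
\sqrt{2/\pi}\,\big(\sqrt{\min(h,n)}-\sqrt x\big)^++O(\Delta_0+\Delta_{5w}+\sqrt w).
$$
If $x$ has rank $l$, then $|\sqrt x-\sqrt l|\le\sqrt w$ by (G2). Outside $\mathcal G$, the error in any depth is $O(n)$. Proposition 8 therefore yields
$$
\mathbb E\max_l\Big|d_l-\sqrt{2/\pi}\,\big(\sqrt{\min(h,n)}-\sqrt l\big)^+\Big|\le \mathbf 1_{\{h<2n\}}\,\mathbb EL+\tilde O(n^{1/3}).
$$

For Theorem 2(a), take $h=\min(m/n,2n)$, with the tree that the chain has at that time.

For Theorem 1, take $h=2n$ and a stationary tree. The statement about the height is then immediate. The statement about the average follows from
$$
\frac1n\sum_{l=1}^n\sqrt{2/\pi}\,(\sqrt n-\sqrt l)=\sqrt{\frac{2n}{9\pi}}+O(n^{-1/2}). \qquad∎
$$

### Proof of Theorem 2(b)

For the lower bound, start from a balanced tree on independent uniform keys. By part (a), after $\lfloor(1-\delta)n^2\rfloor$ updates its height divided by $\sqrt n$ tends in probability to $\sqrt{2(1-\delta)/\pi}$. In the steady state the limit is $\sqrt{2/\pi}$. So the total variation distance tends to $1$.

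For the upper bound, let $m\ge n(n+w+\Lambda)$. Start an arbitrary tree and a stationary tree $m$ updates before the present. Give them the same empty slot, and drive both with the same $(A_k,U_k)$.

W.o.p. every slot is emptied during the first $n\Lambda$ updates. The two key sets then agree from time $h=n+w$ to the present. On $\mathcal G$, (T4) shows that every track started at time $h$ falls off.

Under H, (T3) shows that the age at a current key is the largest starting age among the tracks that end there. All these tracks start at insertions more recent than time $h$. So the two trees have the same keys and the same ages, and by the record description they coincide. Since $n(n+w+\Lambda)=(1+o(1))n^2$, the claim follows. ∎
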